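\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}
\newtheorem{corollary}{Corollary}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\theoremstyle{definition}
\newtheorem{definition}{Definition}
\newtheorem{remark}{Remark}

\newcommand{\F}{\mathcal F}
\newcommand{\PP}{\mathbb P}
\newcommand{\ddc}{dd^c}
\newcommand{\dbar}{\overline\partial}
\newcommand{\eps}{\epsilon}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\dist}{dist}

\title[Unique ergodicity with arbitrary singularities]
{Unique ergodicity of harmonic currents on foliations with arbitrary singularities}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $\F$ be a holomorphic foliation of a compact K\"ahler surface, or a lamination by Riemann surfaces with finitely many singular points in such a surface. We show that all positive harmonic currents directed by $\F$ are multiples of a single one, modulo closed currents. Nothing is assumed about the singularities or the transverse regularity. Hence a holomorphic foliation which directs no positive closed current is uniquely ergodic. For holomorphic foliations we also show that a diffuse closed current and a non-closed one cannot coexist, which answers a question of Dinh and Sibony. On $\PP^2$, unique ergodicity holds as soon as there is no algebraic leaf and no dicritical singular point.
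\end{abstract}

\maketitle

\section{Introduction}

A holomorphic foliation $\F$ of a compact K\"ahler surface $(X,\omega)$ is called uniquely ergodic if it directs exactly one positive harmonic current of mass one. Forn\ae ss and Sibony \cite{FS10} proved this property for foliations of $\PP^2$ with no algebraic leaf and only hyperbolic singular points. The aim of this paper is to do without hyperbolicity.

The known proofs show that the self-intersection of the current vanishes. Near a singular point they rely on the explicit form of the leaves in linearizing coordinates. In general no such coordinates exist, and the self-intersection need not vanish. We replace the local estimates by a global inequality which uses no information on the singular points.

We begin with the terminology. A holomorphic foliation is given locally by holomorphic vector fields $v$ with isolated zeros. A singular point is \emph{hyperbolic} if the linear part of $v$ has nonzero eigenvalues with non-real quotient.

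\begin{definition}
A \emph{laminated set} $(Y,E)$ in $X$ consists of a compact set $Y$, a finite set $E\subsetneq Y$, and a covering of $Y\setminus E$ by flow boxes. A flow box is an open subset $B$ of a coordinate bidisc $\{|z|<1,|w|<1\}$, disjoint from $E$, such that $Y\cap B$ is a disjoint union of holomorphic graphs $V_\alpha=\{w=f_\alpha(z),\ |z|<1\}$, called plaques. Plaques of two boxes are required to meet in relatively open sets.

A \emph{harmonic current} of $(Y,E)$ is a positive $(1,1)$-current $T$ on $X$, supported in $Y$, such that $i\partial\dbar T=0$ and, in each flow box,
\begin{equation}\label{box}
T=\int h_\alpha[V_\alpha]\,d\mu(\alpha).
\end{equation}
Here $\mu$ is a positive measure and the $h_\alpha$ are positive harmonic functions, measurable in $\alpha$. The mass of $T$ is $\|T\|=\int T\wedge\omega$. We call $T$ \emph{diffuse} if it gives no mass to any leaf.
\end{definition}

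A holomorphic foliation is the case where $Y=X$ and $E$ is the singular set. Condition \eqref{box} is then equivalent to $T\wedge\Omega=0$ for the local $1$-forms $\Omega$ defining $\F$, see \cite[Proposition 2.3]{DNS12}. A \emph{closed current} of $\F$ will mean a harmonic current with $dT=0$. Existence is due to Berndtsson and Sibony \cite{BS}, see also \cite{FS05}.

\begin{theorem}\label{exist}
Every closed invariant set of a holomorphic foliation of $X$ which is not contained in the singular set supports a harmonic current of mass one.
\end{theorem}

The strongest uniqueness result that we know of is the following one, of Dinh, Nguy\^en and Sibony \cite{DNS22}. It extends \cite{FS05,FS10} and the work of P\'erez-Garrand\'es \cite{PG} on homogeneous surfaces.

\begin{theorem}\label{known}
Let $\F$ be a holomorphic foliation of $X$ with only hyperbolic singular points, or a bi-Lipschitz lamination in $X$ without singular points. If $\F$ has no nonzero closed current, then it has a unique harmonic current of mass one.
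\end{theorem}

Under the same hypothesis on $\F$, the paper \cite{DNS22} also describes all harmonic currents when closed ones exist. Foliations with an invariant curve and hyperbolic singularities had been treated in \cite{DS18}, and Deroin and Kleptsyn \cite{DK} studied nonsingular transversally conformal foliations by probabilistic methods. For non-hyperbolic points, Chen has obtained results on Lelong numbers \cite{Ch1} and on the Poincar\'e mass \cite{Ch2}. Dinh and Sibony \cite[Problem 3.2]{DS20} ask for a description of the harmonic currents when the singularities are not hyperbolic. They ask in particular whether diffuse closed currents and non-closed currents can coexist. We prove:

\begin{theorem}\label{tri}
Let $\F$ be any holomorphic foliation of a compact K\"ahler surface. The difference of two diffuse harmonic currents of mass one is $i\partial\dbar$-exact. Exactly one of the following holds.
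\begin{enumerate}
\item[(a)] Every harmonic current is a finite or countable combination of invariant compact curves.
\item[(b)] There is a nonzero diffuse closed current. Then all harmonic currents are closed, and the diffuse ones of mass one are cohomologous.
\item[(c)] There is a unique diffuse harmonic current of mass one, and it is not closed.
\end{enumerate}
In particular, if $\F$ has no nonzero closed current, it is uniquely ergodic.
\end{theorem}

Uniqueness can fail in case (b), as the foliation $z\,dw-\sqrt2\,w\,dz=0$ of $\PP^2$ shows. On $\PP^2$ one would like to assume only that there is no algebraic leaf. Recall that a singular point is \emph{dicritical} if the exceptional divisor of its Seidenberg reduction has a non-invariant component. This is equivalent to the existence of infinitely many separatrices.

\begin{theorem}\label{plane}
Let $\F$ be a holomorphic foliation of $\PP^2$ without algebraic leaves. Assume that $\F$ has no dicritical singular point. More generally, it is enough that some closed invariant set $Y$, not contained in the singular set, contains no dicritical point. Then $\F$ is uniquely ergodic.
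\end{theorem}

The main theorem of \cite{FS10} asks that the singular points in $Y$ be hyperbolic. Theorem \ref{plane} allows every eigenvalue ratio outside $\mathbb Q_{>0}$, with no linearizability condition, as well as saddle-nodes and non-dicritical points of any multiplicity. We have not been able to remove the hypothesis on dicritical points. Remark \ref{open} describes the case that remains.

Both theorems rest on the following result, which requires no transverse regularity.

\begin{theorem}\label{main} (MAIN THEOREM)
Let $(Y,E)$ be a laminated set in a compact K\"ahler surface. There is a harmonic current $T_0$, either zero or non-closed, such that every harmonic current has the form $S+cT_0$, where $S$ is a closed current and $c\geq0$. In particular, if there is no nonzero closed current, there is at most one harmonic current of mass one.
\end{theorem}

The proof has two steps. We first show that the non-closed part of a harmonic current gives no mass to polar sets. We then show that, for currents with this property, the contribution of the singular points to the self-intersection of a difference $T^1-T^2$ is nonnegative. The Hodge--Riemann relations give the opposite sign, so this contribution never has to be computed.

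The $L^2$ theory of harmonic currents and the use of the Hodge--Riemann relations come from \cite{FS05}, and the inequality in Lemma \ref{heat}(ii) is in \cite{DNS22}. The first step uses the classical fact that a measure in $W^{-1,2}$ does not charge polar sets \cite{GR}. The second step is modelled on the non-pluripolar product \cite{BT} and on Cegrell's inequalities for plurisubharmonic functions \cite{Ce}. Section \ref{sclosed} adapts arguments of McQuillan \cite{Mc} and Brunella \cite{Br99}, see also \cite{Re}. Section \ref{splane} uses a dimension count in the manner of Siegel and Andreotti \cite{An}.

\section{Proof of the Main Theorem}

We take $X$ connected and $\int\omega^2=1$. We put $d^c=\frac i2(\dbar-\partial)$, so that $\ddc=i\partial\dbar$. Functions are integrated against $\omega^2$, and we define
$$
(\Delta u)\,\omega^2=\ddc u\wedge\omega,\qquad |\nabla u|^2\omega^2=du\wedge d^cu\wedge\omega .
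$$
The norm on forms is scaled so that $N\wedge N=-|N|^2\omega^2$ for real $(1,1)$-forms with $N\wedge\omega=0$. We write $\|\cdot\|_{1,2}$ for the norm of $W^{1,2}$, and $\lesssim$ for an inequality up to a constant factor.

A function $w\in L^1$ with $\Delta w\geq -C$ is called quasi-subharmonic, and we always take its upper semicontinuous representative. A set is \emph{polar} if it is contained in $\{w=-\infty\}$ for such a $w$.

Let $T$ be a positive $\ddc$-closed $(1,1)$-current and let $\sigma=T\wedge\omega$. By Skoda \cite{Sk}, a ball of radius $r$ has $\sigma$-mass $\lesssim r^2$, and $T$ has a Lelong number at each point. We say that $T$ is \emph{non-polar} if $\sigma$ vanishes on polar sets. The \emph{potential} of $T$ is $u=-\int G(\cdot,y)\,d\sigma(y)$, where $G\geq0$ is a Green function of $\Delta$. Thus $u\leq0$, $\Delta u=\sigma-\|T\|$, and
$$
T=\ddc u+R,\qquad \ddc R=0,\qquad R\wedge\omega=\|T\|\,\omega^2 .
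$$
Since $G$ is comparable to $\dist^{-2}$ near the diagonal, $u=-\infty$ wherever the Lelong number is positive. So a non-polar current has zero Lelong number $\sigma$-almost everywhere.

We regularize with the heat flow of the Hodge Laplacian. For a current $S$ and $0<s\leq1$, let $S_s=e^{s\Delta}S$. Since $X$ is K\"ahler, this operation preserves the bidegree and commutes with $d$, $d^c$ and $\omega\wedge$. If $w$ is quasi-subharmonic, then $w_s\to w$ at every point as $s\to 0$.

We need the following standard estimates, see \cite[Chapter 2]{BGV}. The scalar heat kernel is $\lesssim s^{-2}e^{-c\dist(x,y)^2/s}$, and it is $\gtrsim s^{-2}$ when $\dist(x,y)\lesssim\sqrt s$. On $(1,1)$-forms the kernel is
\begin{equation}\label{kernel}
k_s(x,y)\big(\Pi_{xy}+O(s)\big)+O(s),\qquad 0\leq k_s(x,y)\lesssim s^{-2}e^{-c\dist(x,y)^2/s}.
\end{equation}
Here $k_s$ is supported near the diagonal and $\Pi_{xy}$ is parallel transport along the shortest geodesic. The constant $c>0$ may decrease from line to line. Put
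$$
\kappa_s(x)=s+\frac1s\int e^{-c\dist(x,y)^2/s}d\sigma(y),\qquad e(s)=s+\int\kappa_s\,d\sigma .
$$

\begin{lemma}\label{heat}
(i) The functions $\kappa_s$ are uniformly bounded. For $C$ large, the form $Q_s=T_s+C\kappa_s\omega$ is positive, and $\int Q_s\wedge Q_s$ is bounded independently of $s$.

(ii) The form $R$ is in $L^2$. If the Lelong number of $T$ vanishes $\sigma$-almost everywhere, then $e(s)\to0$ and $\int R\wedge R\geq0$.

(iii) Let $M$ be a real $\ddc$-closed $(1,1)$-form in $L^2$ and let $\eta>0$. Then $M=M'+(d\beta)^{1,1}$, where $M'$ is smooth and $\ddc$-closed and $\beta$ is a real $1$-form with $\|\beta\|_{1,2}\leq\eta$.
\end{lemma}

\begin{proof}
The bound on the mass of balls shows that $\kappa_s$ is bounded, and that $\kappa_s(x)\to0$ if the Lelong number at $x$ is zero. The assertion on $e(s)$ follows by dominated convergence. Parallel transport preserves positivity, so \eqref{kernel} gives $Q_s\geq0$.

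The Gaussian bounds give $\int\kappa_s\sigma_s+\int\kappa_s^2\lesssim e(s)$. Since $\ddc R_s=0$, Stokes' formula gives $\int T_s\wedge T_s=\int R_s\wedge R_s$. Therefore
$$
0\leq\int Q_s\wedge Q_s=\int R_s\wedge R_s+O(e(s))=\|T\|^2-\big\|R_s-\|T\|\omega\big\|_{L^2}^2+O(e(s)).
$$
This proves (i) and (ii).

For (iii), the form $\dbar M$ is $\partial$-closed and orthogonal to the harmonic forms. By Hodge theory, $\dbar M=\partial\varrho$ for a $(0,2)$-form $\varrho\in L^2$. The real form $M-\varrho-\overline\varrho$ is closed and in $L^2$. So it equals $H+d\beta_0$, with $H$ harmonic and $\beta_0\in W^{1,2}$. Write $\beta_0=\beta_1+\beta$ with $\beta_1$ smooth and $\|\beta\|_{1,2}\leq\eta$, and take $M'=(H+d\beta_1)^{1,1}$.
\end{proof}

Fix a function $\ell\leq0$, smooth on $X\setminus E$ and equal to $\log\|x\|$ in local coordinates centered at each point of $E$. Then $\ddc\ell\geq-C\omega$. Fix a smooth convex increasing function $\vartheta$ which vanishes on $(-\infty,-1]$ and has $\vartheta(0)=1$. The functions $\chi_k=\vartheta(\ell/k)$ vanish near $E$ and increase to $1$ on $X\setminus E$.

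\begin{lemma}\label{cut}
We have $\int|\ddc\chi_k\wedge T|+\int d\chi_k\wedge d^c\chi_k\wedge T\lesssim1/k$. A positive current $S\leq T$ which is closed on $X\setminus E$ is closed on $X$.
\end{lemma}

\begin{proof}
We have $\ddc\chi_k\geq-C\omega/k$ and $\ddc\chi_k^2\geq2\,d\chi_k\wedge d^c\chi_k-2C\omega/k$. Both left hand sides have integral zero against $T$, which gives the estimate. The current $S$ has no mass on $E$. So for a smooth $1$-form $\gamma$,
$$
\int d\gamma\wedge S=\lim\int\chi_k\,d\gamma\wedge S=-\lim\int d\chi_k\wedge\gamma\wedge S=0
$$
by the Cauchy--Schwarz inequality.
\end{proof}

In particular, the restriction of a closed current to an invariant Borel set is closed.

Now let $T$ be a harmonic current of $(Y,E)$. By \eqref{box} and Harnack's inequality, $dT=\tau\wedge T$ on $X\setminus E$, where $\tau=d\log h_\alpha$ is a locally bounded $1$-form along the leaves. This identity determines $\tau$ almost everywhere. Let $T^{c}$ be the restriction of $T$ to $\{\tau=0\}$, and let $T^{nc}=T-T^c$.

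\begin{lemma}\label{polar}
Both $T^c$ and $T^{nc}$ are harmonic currents. The first is closed. The second is non-polar, and it is not closed unless it is zero.
\end{lemma}

\begin{proof}
The zeros of $dh_\alpha$ are isolated unless $h_\alpha$ is constant. So $T^c$ is the part of the integral \eqref{box} where $h_\alpha$ is constant. It is closed by Lemma \ref{cut}. It remains to prove that $\tau=0$ almost everywhere on $Z=\{w=-\infty\}$, for each quasi-subharmonic $w\leq0$.

Let $\phi=1-e^{\eps w_s}$. Then $\int\phi^2\leq\eps\|w\|_{L^1}$, and
$$
\int|\nabla\phi|^2=-\frac\eps2\int e^{2\eps w_s}\Delta w_s\lesssim\eps .
$$
Let $\gamma$ be a smooth $1$-form supported in a flow box. Since $dT=dR$ and $R\in L^2$,
$$
\Big|\int\phi\,\gamma\wedge\tau\wedge T\Big|=\Big|\int d(\phi\gamma)\wedge R\Big|\lesssim\|\phi\|_{1,2}\lesssim\sqrt\eps .
$$
When $s\to0$ and then $\eps\to0$, the function $\phi$ tends boundedly, at every point, to the indicator function of $Z$. Hence $\int_Z\gamma\wedge\tau\wedge T=0$ for all $\gamma$.
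\end{proof}

The next two sections prove the following statement, which is the technical core of the paper.

\begin{theorem}\label{tech}
If $T^1$ and $T^2$ are non-polar harmonic currents of $(Y,E)$ of mass one, then $T^1-T^2$ is $\ddc$-exact.
\end{theorem}

\begin{proof}[Proof of Theorem \ref{main}]
By Lemma \ref{polar}, it is enough to show that two non-polar, non-closed harmonic currents $T^1,T^2$ of mass one are equal. Their difference is closed by Theorem \ref{tech}. In a flow box, write them with the same measure $\mu$ and with densities $h^1_\alpha,h^2_\alpha\geq0$. The plaques are disjoint, so $h_\alpha^1-h_\alpha^2$ is constant for almost every $\alpha$.

The local currents $\int(h^1_\alpha-h^2_\alpha)^+[V_\alpha]\,d\mu$ glue to a current $S\leq T^1$, the positive part of $T^1-T^2$. It is non-polar, and it is closed by Lemma \ref{cut}. If $S\neq0$, Theorem \ref{tech} applied to $T^1$ and $S/\|S\|$ shows that $T^1$ is closed, which is false. So $T^1\leq T^2$, and equality holds because the masses agree.
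\end{proof}

\section{Proof of Theorem \ref{tech} in the flow boxes}

We show that the self-intersection of a harmonic current vanishes away from $E$, once it is damped near the poles of the potential.

\begin{lemma}\label{local}
Let $T$ be a non-polar harmonic current with potential $u$, and let $Q_s$ be as in Lemma \ref{heat}. For every $\eps>0$ and every compact set $K\subset X\setminus E$,
$$
\lim_{s\to0}\int_Ke^{\eps u_s}\,Q_s\wedge Q_s=0 .
$$
\end{lemma}

\begin{proof}
By \eqref{kernel}, $Q_s\to0$ locally uniformly outside $Y$. So we may assume that $K$ is a small neighborhood of a point of $Y\cap\{z=0\}$ in a flow box $B$. Choose $0<r<1/16$ such that the $3r$-neighborhood of $K$ lies in $B\cap\{|z|<1/4\}$.

Normalize $h_\alpha(0)=1$. Then $\mu$ is finite. The function
$$
\varphi=\frac1\pi\int\log\frac{|w-f_\alpha(z)|}3\,d\mu(\alpha)
$$
is plurisubharmonic and nonpositive on $\{|z|<1,|w|<2\}$, and $\ddc\varphi=\int[V_\alpha]\,d\mu$. By Harnack's inequality, this current is comparable to $T$ on $B\cap\{|z|<1/2\}$. The plaques are disjoint, so Harnack's inequality also shows that on each plaque $\varphi$ is either harmonic or identically $-\infty$.

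Let $\rho_s(a)$ be a smooth radial probability density on $\mathbb C^2$, obtained by cutting off $e^{-c|a|^2/s}$ between the radii $r$ and $2r$ and normalizing. We have $\rho_s\lesssim s^{-2}$. We take $c$ so small that $k_s(x,y)\lesssim\rho_s(x-y)$ for $|x-y|\leq r$. Put $\varphi^s=\varphi*\rho_s$.

\smallskip
\emph{Comparison of the currents.} In the chart, parallel transport of $(1,0)$-forms is the identity plus $O(|x-y|)$. So a positive $(1,1)$-form $t$ satisfies $\Pi_{xy}t\leq2t+C|x-y|^2|t|\,\omega$. With \eqref{kernel} this gives
$$
Q_s\lesssim\ddc\varphi^s+\kappa_s\omega\quad\text{on }K .
$$
As in Lemma \ref{heat}, the terms containing $\kappa_s$ contribute $O(e(s))$ to $\int_KQ_s\wedge Q_s$, and this tends to zero.

\smallskip
\emph{Comparison of the potentials.} For $c_0>0$ small, $\Delta(u-c_0\varphi)\geq-\|T\|$ on $B\cap\{|z|<1/2\}$. Hence $u\leq c_0\varphi+C$ near $K$. Let $A_s(x)\leq 0$ be the mean of $\varphi$ on the ball of center $x$ and radius $\sqrt s$. Since $u\leq0$, the lower bound for the heat kernel gives $u_s\leq c_1A_s+C$ on $K$, with $c_1>0$.

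On the other hand, $\varphi^s\geq C'A_s$. Indeed, on $\{|a|\leq\sqrt s\}$ we use $\rho_s\lesssim s^{-2}$ and $\varphi\le0$, and the means of $\varphi$ on larger spheres are at least $A_s$. Therefore $e^{\eps u_s}\lesssim e^{b\varphi^s}$ on $K$, for some $b>0$.

\smallskip
\emph{Integration along the plaques.} It remains to show that $\int_Ke^{b\varphi^s}(\ddc\varphi^s)^2\to0$. Let $\chi(z)\geq0$ be smooth, equal to $1$ for $|z|\leq1/2$ and supported in $|z|<3/4$. We write one factor $\ddc\varphi^s$ as an average of translated plaques. The integral is then at most $\int m_s(\alpha)\,d\mu(\alpha)$, where
$$
m_s(\alpha)=\int_{V_\alpha}\chi\cdot\big((e^{b\varphi^s}\ddc\varphi^s)*\rho_s\big).
$$
The form $e^{b\varphi^s}\ddc\varphi^s$ is at most $b^{-1}\ddc e^{b\varphi^s}$, and it is also at most $\ddc\varphi^s$. Hence
$$
m_s(\alpha)\leq\frac1b\int_{V_\alpha}(e^{b\varphi^s}*\rho_s)\,\ddc\chi,
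\qquad
m_s(\alpha)\leq\int_{V_\alpha}(\varphi^s*\rho_s)\,\ddc\chi .
$$
The first bound shows that $m_s$ is uniformly bounded. If $\varphi\equiv-\infty$ on $V_\alpha$, the first bound tends to zero, by upper semicontinuity of $\varphi$. If $\varphi$ is harmonic on $V_\alpha$, we use that $\varphi\leq\varphi^s*\rho_s\leq0$ and that $\varphi^s*\rho_s\to\varphi$ pointwise. The second bound then tends to $\int_{V_\alpha}\varphi\,\ddc\chi=0$. We conclude by dominated convergence.
\end{proof}

\section{Proof of Theorem \ref{tech} near the poles and the singular points}

Write $T^i=\ddc u^i+R^i$, and put
$$
T=T^1+T^2,\quad D=T^1-T^2,\quad f=u^1-u^2,\quad N=R^1-R^2,\quad g=u^1+u^2+\ell .
$$
Then $D=\ddc f+N$ and $N\wedge\omega=0$. We have to prove that $N=0$.

For $0<\eps\leq1$ we use the weight
$$
\psi=e^{\eps g_s}\leq 1.
$$
Let $M=R^1+R^2+C_1\omega$, with $C_1$ a large constant, and let
$$
P=\ddc g_s+M_s=(T+\ddc\ell)_s+C_1\omega .
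$$
The form $P$ is $\ddc$-closed. We apply Lemma \ref{heat}(i) to $T^1$, $T^2$ and $\ddc\ell+C\omega$. For $C_1$ large it gives $-P\leq D_s\leq P$, and also $|D_s|\lesssim\sigma_s+1$, where $\sigma=T\wedge\omega$.

Put
$$
\delta=\delta(\eps,s)=\int(1-\psi)\big(\sigma_s+1+|N_s|^2\big).
$$

\begin{lemma}\label{weights}
(i) We have $\lim_{\eps\to0}\limsup_{s\to0}\delta=0$ and $\eps\int\psi|\nabla f_s|^2\lesssim\delta$.

(ii) For every real $1$-form $\beta$,
$$
\eps\int\psi|\beta|^2P\wedge\omega+\eps^2\int\psi|\beta|^2\big(|\nabla f_s|^2+|\nabla g_s|^2\big)\lesssim\|\beta\|_{1,2}^2 .
$$
The constants do not depend on $s$ or $\eps$.
\end{lemma}

\begin{proof}
(i) The heat flow is self-adjoint, so Jensen's inequality gives
$$
\int(1-\psi)\sigma_s\leq\int(1-e^{\eps g_{2s}})\,d\sigma .
$$
When $s\to0$ and then $\eps\to0$, the right hand side tends to $\sigma(\{g=-\infty\})$. This is zero because $T$ is non-polar. The other terms of $\delta$ tend to zero because $N_s\to N$ in $L^2$.

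For $w=u^i_s$ we have $\psi\leq e^{\eps w}$ and $\Delta w\leq\sigma_s$. So
$$
\eps\int\psi|\nabla w|^2\leq\eps\int e^{\eps w}|\nabla w|^2=\int(1-e^{\eps w})\Delta w\leq\delta .
$$

(ii) Let $w$ be one of $u^1_s,u^2_s,\ell_s$, and let $b=|\beta|$. Integration by parts gives
\begin{align*}
\int b^2e^{\eps w}\big(\eps\Delta w+\eps^2|\nabla w|^2\big)&=-2\eps\int b\,e^{\eps w}\,\nabla b\cdot\nabla w\\
&\leq\frac{\eps^2}2\int b^2e^{\eps w}|\nabla w|^2+2\int|\nabla b|^2 .
\end{align*}
We have $\Delta w+C\geq0$ and $\psi\leq e^{\eps w}$. Hence
$$
\int\psi b^2\big(\eps(\Delta w+C)+\eps^2|\nabla w|^2\big)\lesssim\|\beta\|_{1,2}^2.
$$
We add the three inequalities, and use that $P\wedge\omega=(\Delta g_s+C_1+2)\,\omega^2$.
\end{proof}

Until the last step we omit the index $s$ from $f,g,D,N,M$. All these objects are now smooth. The decompositions of Lemma \ref{heat}(iii) for $M$ and $N$ are carried along by the heat flow. So for each $0<\eta\leq1$ we have decompositions $M'+(d\beta)^{1,1}$ and $N'+(d\beta)^{1,1}$ in which the smooth part is bounded by a constant $C_\eta$, and $\|\beta\|_{1,2}\lesssim\eta$. Implied constants are independent of $s,\eps,\eta$.

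If $-P'\leq Q\leq P'$ are real $(1,1)$-forms and $a$ is a real function, the Cauchy--Schwarz inequality gives
\begin{equation}\label{cs}
|da\wedge\beta\wedge Q|\lesssim(da\wedge d^ca\wedge P')^{1/2}\,(|\beta|^2P'\wedge\omega)^{1/2}.
\end{equation}
For $a\in\{f,g\}$ put
$$
G_a=\eps\int\psi\,da\wedge d^ca\wedge P\geq0 .
$$
Each of the forms $\ddc f=D-N$ and $\ddc g=P-M$ is the sum of a form between $-P$ and $P$ and a form bounded in $L^2$. We apply \eqref{cs} to the first summand and the $L^2$ Cauchy--Schwarz inequality to the second. By Lemma \ref{weights}(ii), for $a,a'\in\{f,g\}$,
\begin{equation}\label{basic}
\eps\,\Big|\int\psi\,da\wedge\beta\wedge\ddc a'\Big|\lesssim\|\beta\|_{1,2}\,\big(G_a^{1/2}+1\big).
\end{equation}

\smallskip
\emph{Step 1: $G_g\lesssim1$.} We have $\ddc\psi=\psi(\eps\,\ddc g+\eps^2dg\wedge d^cg)$ and $\int\ddc\psi\wedge P=0$. Hence
$$
G_g=\int\psi\,(M-P)\wedge P\leq\int\psi\,M\wedge P=\int\psi\,M\wedge M+\int\psi\,M\wedge\ddc g .
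$$
The first term is bounded. In the second we decompose $M$ with $\eta=1$. The part $M'$ gives a bounded contribution, since $P$ and $M$ have bounded mass. By Stokes' formula the other part is $-\eps\int\psi\,dg\wedge\beta\wedge\ddc g$. So \eqref{basic} gives $G_g\lesssim1+G_g^{1/2}$.

\smallskip
\emph{Step 2: the mixed term.} Write $N=N'+(d\beta)^{1,1}$. Since $\int N'\wedge\ddc f=0$,
$$
\int\psi\,N\wedge\ddc f=\int(\psi-1)\,N'\wedge(D-N)-\eps\int\psi\,dg\wedge\beta\wedge\ddc f .
$$
By \eqref{basic} and Step 1,
\begin{equation}\label{mixed}
\Big|\int\psi\,N\wedge\ddc f\Big|\lesssim C_\eta\delta+\eta .
\end{equation}

\smallskip
\emph{Step 3: the main term.} Here the sign matters. From the identity $\ddc(df\wedge d^cf)=-(\ddc f)^2$ we get
$$
\int\psi\,(\ddc f)^2=-\int df\wedge d^cf\wedge\ddc\psi=-G_f-G'+\eps\int\psi\,df\wedge d^cf\wedge M,
$$
where $G'=\eps^2\int\psi\,df\wedge d^cf\wedge dg\wedge d^cg\geq0$.

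In the last integral write $M=M'+(d\beta)^{1,1}$. By Lemma \ref{weights}(i), the contribution of $M'$ is $\lesssim C_\eta\delta$. By Stokes' formula, the contribution of $d\beta$ is
$$
-\eps^2\int\psi\,dg\wedge\beta\wedge df\wedge d^cf+\eps\int\psi\,df\wedge\beta\wedge\ddc f .
$$
The first term is $\lesssim\eta\,(G')^{1/2}$, by \eqref{cs} with $P'=df\wedge d^cf$ and Lemma \ref{weights}(ii). The second is $\lesssim\eta\,(G_f^{1/2}+1)$, by \eqref{basic}. The negative terms $-G_f$ and $-G'$ absorb the square roots, and we obtain the upper bound
\begin{equation}\label{sign}
\int\psi\,(\ddc f)^2\leq C\,(C_\eta\delta+\eta) .
\end{equation}

\smallskip
\emph{Step 4: conclusion.} We restore the index $s$. Let $\kappa_s$ be the function associated to $T$, and let $Q_s^i=T^i_s+C\kappa_s\omega\geq0$ and $Q_s=Q^1_s+Q^2_s$. Since $D_s=Q_s^1-Q_s^2$, we have $-D_s\wedge D_s\leq Q_s\wedge Q_s$. We expand $D_s\wedge D_s=(\ddc f_s+N_s)^2$ and use \eqref{mixed} and \eqref{sign}:
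$$
\int|N_s|^2\leq\delta-\int\psi\,N_s\wedge N_s\lesssim(1+C_\eta)\,\delta+\eta+\int\psi\,Q_s\wedge Q_s .
$$

For fixed $\eps$, the last integral tends to zero with $s$. Indeed, for each $j$, its part over $\{\ell\geq-j\}$ tends to zero by Lemma \ref{local}. On $\{\ell<-j\}$ we have $\psi\leq e^{\eps\ell_s}\leq2e^{-\eps j}$ for small $s$, because $\ell\leq\max(\ell,-j)$ and the latter function is continuous. The mass of $Q_s\wedge Q_s$ is bounded by Lemma \ref{heat}(i), and $j$ is arbitrary.

We let $s\to0$, then $\eps\to0$, then $\eta\to0$. This gives $N=0$, and proves Theorem \ref{tech}. \qed

\section{Closed currents near reduced singular points}\label{sclosed}

From now on $\F$ is a holomorphic foliation, $Y=X$ and $E$ is the singular set. We use the following classical facts, see \cite[Chapter 1]{Br}. A singular point is \emph{reduced} if, after multiplication by a constant, the linear part of $v$ has eigenvalues $1$ and $\lambda\notin\mathbb Q_{>0}$. By Seidenberg's theorem, all singular points become reduced after finitely many blow-ups. Up to multiplying $v$ by a unit, a reduced point has one of three forms.
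\begin{itemize}
\item \emph{Saddle-node}, $\lambda=0$. Here $v=A(z,w)\,\partial_z+w^{k+1}\partial_w$, with $k\geq1$ and $A(z,0)=z$. The holonomy of $\{w=0\}$ is tangent to the identity and is not the identity.
\item $\lambda\notin\mathbb R_{\geq0}$. Here $v=z\,\partial_z+\lambda(z,w)\,w\,\partial_w$, with $\lambda(0,0)=\lambda$.
\item \emph{Node}, $\lambda>0$ irrational. Here $v=z\,\partial_z+\lambda w\,\partial_w$ near the closed unit bidisc.
\end{itemize}

A closed current $T$ amounts to a transverse measure invariant under holonomy. Let $\varphi$ be a local plurisubharmonic potential of $T$. The contraction of $T$ with $v$ is zero, so $\dbar(v\varphi)=0$. Thus
$$
b:=v\varphi\quad\text{is holomorphic.}
$$
In coordinates $(t,n)$ in which $v=\partial_t$, it follows that
\begin{equation}\label{pot}
\varphi=2\re\int b\,dt+\varphi_0(n),
\end{equation}
with $\varphi_0$ subharmonic. So on each plaque $\varphi$ is either harmonic or identically $-\infty$.

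At a node we use the local first integral $\zeta=x+iy=\log w-\lambda\log z$. Its real part $x$ is single-valued. For $a\in\mathbb R$, let $\Gamma_a$ be the real hypersurface $\{x=a\}$ in the bidisc minus the axes. It carries the closed current
$$
S_a=\ddc\max\big(\log|w|,\ \lambda\log|z|+a\big).
$$

\begin{lemma}\label{reduced}
Let $T$ be a diffuse closed current and let $p$ be a reduced singular point.

(i) If $p$ is a saddle-node, then $T=0$ near $p$.

(ii) If $\lambda\notin\mathbb R_{\geq0}$, then $b(p)=0$.

(iii) If $p$ is a node, then $T=\int S_a\,d\nu(a)$ in the bidisc, for a finite positive measure $\nu$. A potential is $\|\nu\|\lambda\log|z|+U(x)$, where $U''=\nu$. We have $b(p)=\lambda\|\nu\|/2$, and the Lelong number of the potential at $p$ is $\min(1,\lambda)\|\nu\|$.
\end{lemma}

\begin{proof}
(i) By the Leau--Fatou flower theorem, every point of a small punctured transversal to $\{w=0\}$ has a neighborhood with infinitely many disjoint images under the holonomy or its inverse. The transverse measure is finite and has no atom, so it vanishes near $w=0$. Hence, for small $r$ and then small $r'$, the support of $T$ avoids $\{|z|=r,\ |w|\leq r'\}$. We may also assume that $\re\partial_zA\geq1/2$ on $\{|z|\leq r,\ |w|\leq r'\}$.

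The support is closed and invariant. So its leaves can be continued, inside $|z|<r$, over any path in $0<|w|<r'$. Suppose that it contains two points over the same $w\neq0$. We continue them to the ray $\arg w=\pi/k$, and then along this ray towards $0$. On the ray, the flow time $t=-1/(kw^k)$ is real and tends to $+\infty$. The difference of the two $z$-coordinates satisfies $\frac d{dt}\log|z_1-z_2|\geq1/2$, which is impossible in a bounded disc. So the support has at most one point over each $w\neq0$. Since $T$ is diffuse, it vanishes near $p$.

(ii) Suppose that $b(p)\neq0$. The set of $\xi\in\mathbb C$ with $\re\xi\cdot\re(\lambda\xi)<0$ is open, nonempty and symmetric. So it contains a $\xi$ with $\re(\xi b(p))>0$. Say $\re\xi>0>\re(\lambda\xi)$; the other case is the same with $z$ and $w$ exchanged.

In a small bidisc, the real flow of $\xi v$ decreases $|w|$ and increases $\log|z|$ at bounded speed. By \eqref{pot}, it increases $\varphi$ at a speed bounded below. As $\varphi$ is bounded above, we get $\varphi\leq c\log|z|+C$ with $c>0$. Then $T$ charges the separatrix $\{z=0\}$, a contradiction.

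(iii) The holonomy acts on $\zeta$ by the translations in $2\pi i(\mathbb Z+\lambda\mathbb Z)$, which are dense in $i\mathbb R$. So the transverse measure has the form $\frac12\,d\nu(x)\,dy$, and $T=\int S_a\,d\nu(a)$. The measure $\nu$ is finite because the transversals $\{z=1,|w|\leq1\}$ and $\{w=1,|z|\leq1\}$ have finite measure. A potential is
$$
\int\big(\max(\log|w|,\lambda\log|z|+a)-a^+\big)\,d\nu(a).
$$
The formulas follow from this expression. Adding a pluriharmonic function does not change $b(p)$, since $v(p)=0$.
\end{proof}

Assume that all singular points are reduced. Let $W$ be the union of the leaves which meet the bidisc of some node. It is open and invariant. By Lemma \ref{reduced}(iii) and transport by holonomy, a diffuse closed current is locally on $W$ an average of smooth measures on real hypersurfaces. Polar sets have Hausdorff dimension at most $2$. Therefore:
\begin{equation}\label{W}
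\text{\emph{the restriction to $W$ of a diffuse closed current is non-polar.}}
\end{equation}

\begin{lemma}\label{orth}
Assume that all singular points are reduced. Let $T^*$ be a diffuse closed current which vanishes near every node, and let $\theta$ be a smooth closed real $(1,1)$-form in its class. Then $\int\theta\wedge T=0$ for every harmonic current $T$.
\end{lemma}

\begin{proof}
Write $T^*=\theta+\ddc\varphi$ with $\varphi\leq0$. Locally $\theta=\ddc h$, and $b=v(\varphi+h)$ is holomorphic. Near each point there is a holomorphic $1$-form $\beta$ with $\beta(v)=b$. This is clear at regular points. Near a point where $T^*$ vanishes we take $\beta=\partial(\varphi+h)$. By Lemma \ref{reduced}, at the remaining points $b$ vanishes, and the components of $v$ generate the maximal ideal.

We glue the forms $\beta-\partial h$ by a partition of unity. This gives a smooth $(1,0)$-form $\gamma$ on $X$ with $\gamma(v)=v\varphi$. The restriction of $\gamma+\partial h$ to each plaque is holomorphic, so $i\dbar\gamma=\theta$ along the leaves. If $T$ is closed, it follows that $\int\theta\wedge T=i\int d\gamma\wedge T=0$.

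By Lemma \ref{polar}, it remains to treat a non-polar $T$. By \eqref{pot}, the bounded Borel function $e^{\eps\varphi}$ is smooth along the leaves, where
$$
\partial e^{\eps\varphi}=\eps e^{\eps\varphi}\gamma,\qquad \ddc e^{\eps\varphi}=\eps e^{\eps\varphi}(-\theta+\eps\,i\gamma\wedge\overline\gamma).
$$
A partition of unity and Green's formula on the plaques give $\int\ddc(\chi_ke^{\eps\varphi})\wedge T=0$, with derivatives taken along the leaves. Letting $k\to\infty$ and using Lemma \ref{cut}, we get
$$
\int e^{\eps\varphi}(-\theta+\eps\,i\gamma\wedge\overline\gamma)\wedge T=0 .
$$
Since $T$ does not charge $\{\varphi=-\infty\}$, the lemma follows when $\eps\to0$.
\end{proof}

\section{Proof of Theorem \ref{tri}}

We first reduce to the case of reduced singularities. Let $T$ be a diffuse harmonic current, and blow up a point of $E$. The lift of $T$ to the complement of the exceptional curve, extended by zero, is a positive $\ddc$-closed current. This is known \cite{AB}, and here is a short proof.

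We have $\vartheta'(\ell/k)(\ddc\ell+C\omega)\leq k\,\ddc\chi_k+C'\omega$. By Fatou's lemma, $(\ddc\ell+C\omega)\wedge T$ has finite mass on $X\setminus E$. For $C$ large, $\ddc\ell+C\omega$ dominates a K\"ahler form of the blow-up, so the lift has finite mass. If $\phi$ is a smooth function on the blow-up, we let $k\to\infty$ in $\int\ddc(\chi_k\phi)\wedge T=0$. By Lemma \ref{cut}, the lift is $\ddc$-closed.

We call this lift the strict transform. It is a diffuse harmonic current of the lifted foliation. If two strict transforms are proportional modulo $\ddc$-exact currents, so are their direct images. So, to prove the first assertion, we may assume that all singular points are reduced.

If every diffuse harmonic current is non-polar, the assertion is Theorem \ref{tech}. Otherwise, by Lemma \ref{polar}, some diffuse closed current charges a polar set. By \eqref{W}, its restriction $T^*$ to $X\setminus W$ is not zero. This is a diffuse closed current which vanishes near every node. We normalize $\|T^*\|=1$ and take for $\theta$ the harmonic form in its class, so that $\theta\wedge\omega=\omega^2$.

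Let $T=\ddc u+R$ be any diffuse harmonic current of mass one. Its Lelong numbers vanish outside $E$. Lemmas \ref{orth} and \ref{heat}(ii) give
$$
\int\theta\wedge\theta=0,\qquad\int\theta\wedge R=0,\qquad\int R\wedge R\geq0 .
$$
Since $(R-\theta)\wedge\omega=0$, we get
$$
\|R-\theta\|_{L^2}^2=-\int(R-\theta)^2\leq0 .
$$
So $T=\theta+\ddc u$ for all such $T$, and the first assertion is proved.

For the rest, we return to the original surface. The current $T^{nc}$ is diffuse, because it has zero Lelong number almost everywhere. Siu's decomposition of $T^c$ then shows that every harmonic current is the sum of a diffuse one and a combination of invariant compact curves.

If there is no nonzero diffuse current, we are in case (a). If there is a nonzero diffuse closed current, the first assertion gives (b). In the remaining case every diffuse current $T$ equals $T^{nc}$, and the proof of the Main Theorem gives (c). The last statement follows from Theorem \ref{exist}. \qed

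\medskip

As in \cite{FS10}, uniqueness has a consequence for every individual leaf.

\begin{corollary}
Let $\F$ be a holomorphic foliation of a compact K\"ahler surface with no nonzero closed current, and let $T$ be its harmonic current of mass one. Every leaf has a universal covering $\phi$ defined on the unit disc. The currents $\phi_*\big(\log^+\frac r{|\zeta|}\big)$, normalized to have mass one, converge to $T$ as $r\to1$.
\end{corollary}

\begin{proof}
The following facts hold for arbitrary isolated singularities, see \cite{BuS}, \cite[Section 5]{FS05} and \cite[Section 1]{DNS22}. In the absence of closed currents the leaves are hyperbolic, and every cluster value of the normalized currents is a harmonic current. By Theorem \ref{tri}, $T$ is the only possible cluster value.
\end{proof}

\section{Proof of Theorem \ref{plane}}\label{splane}

Let $\F$ be a foliation of $\PP^2$ of degree $d$ without algebraic leaves. Let $\pi:X\to\PP^2$ be its minimal Seidenberg reduction.

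Assume that $\F$ is not uniquely ergodic. All its harmonic currents are diffuse, so we are in case (b) of Theorem \ref{tri}, and they are all closed. We apply Theorem \ref{tri} on $X$ and on its further blow-ups. On each of these surfaces, the strict transforms of the currents of mass one have proportional classes. These classes have the same direct image in $\PP^2$, so they are equal. In particular, the strict transforms on $X$ have the same Lelong number at each singular point. Let $\theta$ be a smooth form in their common class on $X$.

\begin{proposition}\label{nodes}
Under these assumptions, there is a nonzero diffuse closed current on $X$ which vanishes near every node.
\end{proposition}

We first deduce the theorem. By Theorem \ref{tri}, the current of Proposition \ref{nodes} has class proportional to that of $\theta$. By Lemma \ref{orth}, $\int\theta\wedge\theta=0$, and $\int_C\theta=0$ for each invariant exceptional curve $C$.

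A non-invariant exceptional curve $C$ lies over a dicritical point, hence over a point outside the set $Y$ of Theorem \ref{plane}. By Theorem \ref{exist}, $Y$ supports a current of mass one. Its strict transform vanishes near $C$, so again $\int_C\theta=0$. Therefore the class of $\theta$ is the pull-back of a K\"ahler class of $\PP^2$. This contradicts $\int\theta\wedge\theta=0$, and Theorem \ref{plane} follows.

\begin{proof}[Proof of Proposition \ref{nodes}]
Suppose that there is no such current. We will construct an algebraic leaf.

Let $T^i=\theta+\ddc\varphi^i$, $i=1,2$, be the strict transforms of two distinct currents of mass one. Their restrictions to $X\setminus W$ vanish near the nodes, so they are zero. Hence the $T^i$ are non-polar, by \eqref{W}, and they are determined by their measures $\nu^i$ at the nodes. The Lelong numbers agree, so $\|\nu^1\|=\|\nu^2\|$ at each node, by Lemma \ref{reduced}(iii).

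\smallskip
\emph{Step 1: the function $f=\varphi^1-\varphi^2$ is a first integral.} The holomorphic functions $vf$ define a section of a line bundle on $X$. By Lemma \ref{reduced}, they vanish at every nondegenerate singular point, including the nodes, and $f$ is pluriharmonic near the saddle-nodes. As in Lemma \ref{orth}, there is a smooth $(1,0)$-form $\gamma$ with $\gamma(v)=vf$.

On $T^1$-almost every plaque, $f$ is finite and harmonic, with $\partial f=\gamma$. We apply Stokes' formula along the plaques to the bounded form $\chi_k\arctan(f)\,d^cf$ and let $k\to\infty$. This gives
$$
\int(1+f^2)^{-1}\,i\gamma\wedge\overline\gamma\wedge T^1=0 .
$$
So $vf=0$ almost everywhere for $T^1$. Since $T^1$ does not charge curves, $vf\equiv0$.

\smallskip
\emph{Step 2: a closed current which charges one hypersurface $\Gamma_a$.} For $t\in\mathbb R$ let
$$
T^t=\theta+\ddc\max(\varphi^1,\varphi^2+t)=T^2+\ddc\max(f,t).
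$$
This current is positive and closed. By Step 1, the local potentials of $T^1$ and $T^2$ have the same function $b$ in \eqref{pot}, so $T^t$ is directed by the foliation. It is diffuse, because its Lelong numbers are at most those of $T^1$.

Choose a node $p$ at which $\nu^1\neq\nu^2$. There $f=U(x)+H$, where $U''=\nu^1-\nu^2$ and $H$ is pluriharmonic with $vH=0$. A node has no nonconstant holomorphic first integral, so $H$ is constant, and we include it in $U$. The function $U$ is a nonconstant difference of convex functions. Choose a point $a$ at which $U'(a)$ exists and is not zero, and let $t=U(a)$. The measure $\nu^2+\max(U,t)''$ of $T^t$ at $p$ has an atom at $a$.

Let $\Lambda$ be the union of the leaves which meet $\Gamma_a$, and let $T$ be the restriction of $T^t$ to $\Lambda$. Then $T$ is closed, and $T\geq m_0S_a$ near $p$ for some $m_0>0$.

\smallskip
\emph{Step 3: a flat section along $\Lambda$.} Consider a holonomy germ between two points of $\Gamma_a$, written in the coordinate $\zeta$. It preserves the transverse measure of $T^t$. So it sends the line $\{x=a\}$ to a real analytic arc of which every subarc has positive measure. An analytic arc not contained in a vertical line has measure zero for $d\nu(x)\,dy$. Hence the germ preserves the line $\{x=a\}$ and the measure $dy$ on it. It is therefore of the form $\zeta\mapsto\pm\zeta+\text{const}$.

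Let $N_\F$ be the normal bundle. Its dual is generated locally by the contraction $\Omega$ of $dz\wedge dw$ with $v$. A section $\phi\,\Omega^{-r}$ of $N_\F^{r}$ is invariant under holonomy, or \emph{flat}, when
\begin{equation}\label{flat}
v\phi=r\,(\operatorname{div}v)\,\phi .
\end{equation}
We have just shown that $(\partial/\partial\zeta)^2$ extends by holonomy from $\Gamma_a$ to a flat Borel section $\xi$ of $N_\F^2$ over $\Lambda$. On $\Gamma_a$ it agrees with the section $\xi_0=(zw)^2\Omega^{-2}$, which is holomorphic and flat near $p$.

Fix smooth metrics on all line bundles, and put $\Psi=\frac12\log(1+\|\xi\|^2)$. Derivatives of functions of $\xi$ are taken along the leaves. For $C$ large, $\Theta:=\ddc\Psi+C\omega\geq\omega$ along the leaves. The support of $T$ contains no saddle-node, so \eqref{flat} gives $|d\Psi|\lesssim\dist(\cdot,E)^{-1}$ on it. Stokes' formula and the bound on the mass of balls give
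$$
\int\chi_k\,\ddc\Psi\wedge T=-\int d\chi_k\wedge d^c\Psi\wedge T\lesssim\frac1k\int_{\{\ell\geq-k\}}\frac{T\wedge\omega}{\dist(\cdot,E)^2}\lesssim1 .
$$
Hence $\int\Theta\wedge T<\infty$.

\smallskip
\emph{Step 4: the germ $\xi_0$ is algebraic.} Let $L=\pi^*\mathcal O(m)$, with $m$ so large that $L\otimes N_\F^{-2}$ has a nonzero section $\varsigma$. For an integer $n$, consider the expressions
$$
A(\xi)=\sum_{j=0}^nA_j\,(\varsigma\xi)^j,
$$
where $A_j$ is a homogeneous polynomial of degree $m(n-j)$. They take values in $L^n$, and the coefficients range over a space of dimension at least $n^3/6$. So there is a nonzero $A$ such that $A(\xi_0)$ vanishes at $p$ to order $q\gtrsim n^{3/2}$. We claim that $A(\xi_0)\equiv0$ if $n$ is large. Suppose that this is not so. Implied constants below do not depend on $n$ or $A$.

The function $F=\log\|A(\xi)\|-n\Psi$ is bounded above, and $\ddc F\geq-Cn\Theta$ along the leaves on which it is not identically $-\infty$. The functions $F_j=\frac12\log(e^{2F}+e^{-2j})$ are bounded and satisfy the same inequality on all leaves of $\Lambda$. Their derivatives along the leaves are locally bounded outside $E$. This follows from \eqref{flat}, because $e^{2F}$ comes from a smooth function on the compact bundle $\PP(\mathcal O\oplus N_\F^2)$.

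By Stokes' formula and Lemma \ref{cut},
$$
\int\chi_k\,\ddc F_j\wedge T=\int F_j\,\ddc\chi_k\wedge T\to0\quad\text{as }k\to\infty .
$$
So the positive measure $(\ddc F_j+Cn\Theta)\wedge T$ has mass $\lesssim n$.

Define $F^0$ and $F_j^0$ near $p$ by the same formulas, with $\xi_0$ in place of $\xi$. Then $\ddc F^0\geq-Cn\omega$, and $F^0$ has Lelong number at least $q$ at $p$. Let $\chi\geq 0$ be a fixed cut-off function equal to $1$ near $p$. Since $T\geq m_0S_a$, we get
$$
\int\chi\,(\ddc F^0_j+Cn\omega)\wedge S_a\lesssim n .
$$
The potential of $S_a$ is locally bounded outside $p$, and $F_j^0$ decreases to $F^0$. Hence the measures converge to the positive measure $(\ddc F^0+Cn\omega)\wedge S_a$. Up to a normalizing constant, the mass of the limit at $p$ is at least the product of the two Lelong numbers. For these two facts see \cite[Chapter III, Sections 4 and 7]{De}. We obtain $q\min(1,\lambda)\lesssim n$, which is false for large $n$. The claim is proved.

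\smallskip
\emph{Step 5: an algebraic leaf.} By Step 4, $\xi_0$ is a branch of a multivalued algebraic section of $N_\F^2$. All branches obtained by analytic continuation are nonzero and flat. Their product is a nonzero flat rational section of a positive power of the normal bundle on $\PP^2$. This normal bundle is $\mathcal O(d+2)$, so the section has a nonempty divisor. By \eqref{flat}, $v\phi/\phi$ is holomorphic for each local expression $\phi$ of the section. Hence each component of the divisor is invariant. This contradicts the absence of algebraic leaves.
\end{proof}

\begin{remark}\label{open}
We do not know whether every foliation of $\PP^2$ without algebraic leaves is uniquely ergodic. The proof shows what a counterexample must look like. All its harmonic currents are closed. Their strict transforms on the Seidenberg reduction lie on a single ray of cohomology classes, of self-intersection zero. Finally, the closure of every leaf contains a dicritical singular point.
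\end{remark}

\end{document}
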